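\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}

\title[Liouville--Green approximations with arbitrary turning points]{Liouville--Green approximations with arbitrary turning points and the computation of Bessel functions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Error bounds for special functions with large parameters are usually derived for one configuration of turning points at a time. We prove a result that covers all configurations. Away from at most $4dr^8$ points, every linear differential system of dimension $r$ with rational coefficients of degree $d$ has local fundamental matrices $Ge^Q$, where $Q$ is diagonal and the condition number of $G$ is bounded by a power of the size $M$ of the coefficients. Nothing is assumed about eigenvalues or turning points. It follows that $\OO(\log M)$ elementary approximations describe the solutions on an interval. It also follows that the system can be solved, with a guaranteed backward error, in expected time polynomial in $r$, $d$, the bit length of the coefficients and the number of digits. As an application, the Hankel and Bessel functions of arbitrary complex order and argument are computable in deterministic polynomial time.
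\end{abstract}
\maketitle

\section{Introduction and main results}\label{s1}

The behaviour of the Bessel function $J_\nu(z)$ of large order depends on the position of $z$ relative to the turning point $z=\nu$. Away from this point one has Debye's expansions in elementary functions. Close to it, Nicholson and Debye found series of a different kind, such as
\begin{equation}\label{nich}
J_\nu(z)\sim\frac1{3\pi}\sum_{n=0}^\infty 6^{\frac{n+1}3}B_n(\kappa)\sin\Big(\frac{(n+1)\pi}3\Big)\frac{\Gamma(\frac{n+1}3)}{z^{\frac{n+1}3}},
\end{equation}
where $\kappa=z-\nu=o(z^{1/3})$ and the $B_n$ are polynomials \cite[Ch.~8]{Watson}. Olver's expansions in Airy functions connect the two ranges \cite[Ch.~11]{Olver}. Nemes \cite{Nemes} obtained exact remainders for \eqref{nich} and its companions, and deduced simple error bounds when $\kappa=0$. For $\kappa\neq0$, his bounds contain integrals of Hankel functions that have to be evaluated numerically.

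This situation is typical. Each new arrangement of saddles or turning points calls for a new expansion and a new error analysis; see Olver's list of unsolved problems \cite{Olver75} and, for later progress, \cite{BHNO,Dunster}. There is a general reduction theory for linear systems
\begin{equation}\label{sys}
y'=A(z)y,\qquad y\in\mathbb C^r,
\end{equation}
due to Iwano and Sibuya \cite{IS} and others \cite{Wasow}. It concerns one parameter tending to infinity, and its constants depend on the equation.

One reason for wanting computable error bounds is to evaluate solutions, with guaranteed accuracy, at a cost that hardly grows with the parameters. If $A$ has size $M$, the solutions may oscillate $M$ times on a unit interval, while the coefficients take only about $\log M$ digits to write down. For a fixed equation there are algorithms whose cost is nearly linear in the precision \cite{vdH}. These, like the general complexity bounds in \cite{PG}, cost a power of $M$, and large parameters remain a difficulty for rigorous software \cite{Johansson}. Solvers based on phase functions have running times that are observed to be independent of $M$ \cite{AB,AuB,HuB}, even for second-order equations with turning points \cite{Bremer}. The error analyses of such methods known to us \cite{AB,AKKM,HBR} assume that turning points are absent.

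Our purpose is to obtain estimates for \eqref{sys} that hold for all values of all parameters, whatever the turning points do, and to deduce that the cost is polynomial in $\log M$. As far as we know, no such bound was available for a general equation, even of the second order.

Throughout, $\|\cdot\|$ is the Euclidean norm or the corresponding operator norm, and implied constants are absolute. A rational matrix has \emph{degree at most} $d\ge1$ if it equals $P/q$, where the matrix polynomial $P$ and the scalar polynomial $q$ have degree at most $d$. Our first theorem is an exact form of the Liouville--Green approximation.

\begin{theorem}\label{t1}
Let $A$ be an $r\times r$ rational matrix of degree at most $d$. There is a set $Z\subset\mathbb C$ of at most $4dr^8$ points, containing the poles of $A$, with the following property. Suppose that the disc $|z-z_0|<\varrho$ does not meet $Z$, and put
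\[
M=\varrho\max_{|z-z_0|\le\varrho/2}\|A(z)\|.
\]
Then in the disc $|z-z_0|<\varrho/(2560\,dr^{14})$ the system \eqref{sys} has a fundamental matrix
\[
Y(z)=G(z)e^{Q(z)},
\]
where $G$ and $Q$ are holomorphic, $Q$ is diagonal, and
\begin{equation}\label{main}
\|G\|\le1,\qquad \|G^{-1}\|\le\big(32r^6(1+M)\big)^{r^2},\qquad \|\Re Q\|\le M .
\end{equation}
\end{theorem}

The point is the second inequality in \eqref{main}: the trivial choice $Q=0$ gives a bound exponential in $M$. Neither the number of exceptional points nor the relative size of the disc depends on the size of the coefficients. The theorem is therefore uniform in any number of parameters.

The points of $Z$ play the role of turning points, but they cannot in general be read off from the eigenvalues of $A$. For instance, the eigenvalues of $M\left(\begin{smallmatrix}-z&1\\-z^2&z\end{smallmatrix}\right)$ vanish identically, yet the first component of every solution satisfies $y_1''=-My_1$.

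The second theorem gives elementary approximations on a whole interval, which may contain any number of turning points.

\begin{theorem}\label{t2}
Let $A$ be an $r\times r$ polynomial matrix of degree at most $d$, with $\|A(z)\|\le M$ for $|z|\le2$, where $M\ge2$. Then $[0,1]$ can be divided into $\OO(d^2r^{22}\log M)$ intervals with the following property. For every $0<\varepsilon<1$, on each interval, \eqref{sys} has a fundamental matrix
\[
Y=(I+F)\,G_\varepsilon e^{Q_\varepsilon},\qquad\|F\|\le\varepsilon,
\]
where $G_\varepsilon$ and $Q_\varepsilon$ are polynomial matrices of degree $\OO(r^2\log(rM)+\log(1/\varepsilon))$ and $Q_\varepsilon$ is diagonal.
\end{theorem}

Approximations of this kind can also be found quickly. To state this, we write rational numbers in binary and specify a polynomial by the full list of its coefficients. The \emph{length} of an input is its total number of bits, and time is measured in bit operations. A \emph{floating-point vector} is $2^ew$, where $w$ has entries in $\mathbb Q(i)$ and the integer $e$ is written in binary.

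\begin{theorem}\label{t3}
There is an algorithm with the following properties. Its input is a square rational matrix $A$ over $\mathbb Q(i)$ without poles on $[0,1]$, a floating-point vector $y_0$ and a positive integer $p$. Its output is a floating-point vector $\tilde y$ that is the exact value at $1$ of the solution of
\begin{equation}\label{back}
y'=(A+E)y,\qquad y(0)=y_0,\qquad\text{where}\quad\int_0^1\|E(x)\|\,dx\le2^{-p},
\end{equation}
for some piecewise continuous matrix $E$. The algorithm uses random bits, but its output is always correct. Its expected running time is polynomial in $p$ and the length of the input, the dimension and the degree being part of the input. For each fixed dimension there is a deterministic polynomial-time algorithm.
\end{theorem}

Polygonal paths in the complex plane reduce to $[0,1]$ by affine changes of variable. Analytic coefficients can be replaced by their Taylor polynomials, since the cost is polynomial in the degree. In two important cases the backward error in \eqref{back} gives the natural bound for the error itself.

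\begin{corollary}\label{c1}
Let $y$ be the solution of \eqref{sys} with $y(0)=y_0$. Within the time bounds of Theorem~\ref{t3} one can achieve
\begin{itemize}
\item[(i)] $\|\tilde y-y(1)\|\le2^{-p}\|y_0\|$, if $A+A^*\le0$ on $[0,1]$;
\item[(ii)] $\|\tilde y-y(1)\|\le2^{-p}\exp\big(\int_0^1|\Re\sqrt{q(x)}|\,dx\big)\|y_0\|$, if $A=\left(\begin{smallmatrix}0&1\\q&0\end{smallmatrix}\right)$.
\end{itemize}
\end{corollary}

Part (i) includes every Schr\"odinger equation $iy'=H(x)y$ with a rational Hermitian matrix $H$, whatever its level crossings. In part (ii), the exponential is the usual Liouville--Green weight, and it equals $1$ in an oscillatory range.

Our last theorem returns to the functions in \cite{Nemes}. It places no restriction on $\kappa=z-\nu$ or on the phases of $\nu$ and $z$.

\begin{theorem}\label{t4}
Let $\mathcal C_\nu$ be the principal branch of $J_\nu$, $H^{(1)}_\nu$ or $H^{(2)}_\nu$. Given $\nu,z\in\mathbb Q(i)$ with $z\ne0$ and a positive integer $p$, one can compute $\mathcal C_\nu(z)$ and $\mathcal C_\nu'(z)$ with errors at most
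\[
2^{-p}\big(|\mathcal C_\nu(z)|+|\mathcal C_\nu'(z)|\big),
\]
deterministically and in time polynomial in $p$ and the length of $(\nu,z)$.
\end{theorem}

The function $Y_\nu$ is then obtained with an error that is small relative to the larger of the two Hankel functions and their derivatives.

The proof of Theorem~\ref{t1} uses no asymptotic series. It works with the equation $X'=AX-XA$, whose slowly varying solutions are familiar from adiabatic theory \cite{Nenciu}. We show that all solutions of this equation are controlled in a small disc by their values at two suitable points. The singular value decomposition then supplies a complete set of projections of norm $1$ at both points.

Several ingredients have precedents. A similar use of singular vectors occurs in the work of de Hoog and Mattheij \cite{dHM} on boundary value problems. The link between bounded projections and diagonalisation is classical \cite{Coppel}. The passage from a system to scalar equations of controlled degree is standard; see, for example, \cite{NY}.

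The paper is arranged as follows. Section~\ref{s2} contains the proof of Theorem~\ref{t1}, and Section~\ref{s3} the error bounds of Theorem~\ref{t2}. The algorithm is described in Section~\ref{s4} and applied to the Hankel and Bessel functions in Section~\ref{s5}. Section~\ref{s6} discusses the limits of the results. Corollary~\ref{c1} is proved in Appendix~\ref{app}.

\section{Proof of the exact factorisation}\label{s2}

In this section $R=r^2$ and $\Delta=dR^2$. We study the equation
\begin{equation}\label{lax}
X'=AX-XA .
\end{equation}
Its solutions are the matrices $YCY^{-1}$, where $Y$ is a fundamental matrix of \eqref{sys} and $C$ is constant. By the \emph{characteristic roots} of a scalar equation
\begin{equation}\label{scalar}
y^{(m)}+a_1(z)y^{(m-1)}+\dots+a_m(z)y=0
\end{equation}
we mean the zeros $\lambda_1(z),\dots,\lambda_m(z)$ of $\lambda^m+a_1(z)\lambda^{m-1}+\dots+a_m(z)$.

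\subsection{The exceptional set}

\begin{lemma}\label{l1}
There is a set $Z$ of at most $4dr^8$ points, containing the poles of $A$, such that the following holds in any disc $|z-z_0|<\varrho$ that does not meet $Z$. For each of the $R$ positions in a matrix there is an equation \eqref{scalar}, with $1\le m\le R$, satisfied by the entry in that position of every solution of \eqref{lax}. Its characteristic roots can be labelled so that
\begin{equation}\label{slow}
|\lambda_j(z)-\lambda_j(z_0)|\le40\Delta\,\frac{|z-z_0|}{\varrho}\,|\lambda_j(z_0)|\qquad\text{for}\quad|z-z_0|\le\frac{\varrho}{20\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $X$ as a column of length $R$. Then \eqref{lax} reads $X'=q^{-1}\mathcal PX$, with $\deg\mathcal P\le d$. An entry of $X$ is $y=e_0X$ for a constant row $e_0$, and
\[
y^{(k)}=q^{-k}e_kX,\qquad e_{k+1}=qe_k'-kq'e_k+e_k\mathcal P,\qquad\deg e_k\le kd .
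\]
Let $m$ be the least integer for which $e_0,\dots,e_m$ are linearly dependent over $\mathbb C(z)$. Cramer's rule gives $\sum c_ke_k=0$, where $c_m\not\equiv0$ and each $c_k$ is, up to sign, an $m\times m$ minor of degree at most $d(\frac12m(m+1)-k)$. Hence $\sum b_ky^{(k)}=0$, where $b_k=c_kq^k$ has degree at most $\Delta$.

Let $f(z,\lambda)$ be the product of the distinct irreducible factors of $\sum b_k(z)\lambda^k$ that involve $\lambda$, omitting the factor $\lambda$ itself. Put into $Z$ the zeros of $b_m$ and, if $f\ne1$, those of $f(z,0)$ and of the resultant of $f$ and $\partial f/\partial\lambda$ with respect to $\lambda$. None of these polynomials vanishes identically, and together they have at most $(2R+1)\Delta$ zeros. Doing this for every position and adding the zeros of $q$ gives at most $3R^2\Delta+d\le4dr^8$ points.

In a disc that does not meet $Z$, the characteristic roots are holomorphic, and each is either identically zero or free of zeros. A non-constant root $\lambda_j$ takes any value $c$ at most $\Delta$ times. Indeed, $\lambda_j$ annihilates an irreducible factor $f_1$ of $f$, and $f_1(z,c)$ is a non-zero polynomial of degree at most $\Delta$. It follows that the range of $g=\log\lambda_j$ contains no open disc of radius greater than $\pi\Delta$, since such a disc contains $\Delta+1$ points congruent modulo $2\pi i$.

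Landau's constant is at least $\frac12$ \cite{Ahlfors}. Thus the image under $g$ of a disc with centre $z$ and radius $s$ contains a disc of radius $s|g'(z)|/3$. Taking $s=\varrho/2$ gives $|g'(z)|\le6\pi\Delta/\varrho<20\Delta/\varrho$ for $|z-z_0|\le\varrho/2$. Now \eqref{slow} follows from $e^t-1\le2t$ for $0\le t\le1$.
\end{proof}

\subsection{A two-point estimate}

Let $0<\beta\le\frac12$, and let $\Omega$ be the closed rhombus in the $w$-plane with vertices $\pm1$ and $\pm i\tan\beta$. It lies in the closed unit disc and contains the disc $|w|\le\sin\beta$. We write $\|u\|_\Omega=\max_\Omega|u|$ and $D=d/dw$.

\begin{lemma}\label{l2}
Let $y$ be holomorphic near $\Omega$ and satisfy an equation of the form \eqref{scalar} there. Suppose that there are numbers $\mu_1,\dots,\mu_m$ such that
\[
|\Re\mu_j|\ge|\mu_j|\sin2\beta,\qquad|\lambda_j(w)-\mu_j|\le\frac{\sin\beta}{4m}\,|\mu_j|\quad(w\in\Omega).
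\]
Then
\[
\|y\|_\Omega\le\Big(\frac4{\sin\beta}\Big)^mb,\qquad\text{where}\quad b=\max_{0\le k<m}\max_\pm|y^{(k)}(\pm1)|.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be one of the $\mu_j$. For any $u$ holomorphic near $\Omega$ we claim that
\begin{equation}\label{one}
\|u\|_\Omega\le\max_\pm|u(\pm1)|+\min\Big(2,\frac1{|\mu|\sin\beta}\Big)\|(D-\mu)u\|_\Omega .
\end{equation}
If $\Re\mu\le0$, integrate along the segment from $-1$ to $w$:
\[
u(w)=e^{\mu(w+1)}u(-1)+\int_{-1}^we^{\mu(w-s)}(D-\mu)u(s)\,ds .
\]
The segment has length at most $2$ and makes an angle at most $\beta$ with the real axis. Hence $\Re(\mu(w-s))\le-|\mu||w-s|\sin\beta$, which gives \eqref{one}. If $\Re\mu>0$, integrate from $1$ instead.

Put $P_k=\prod_{j\le k}(1+|\mu_j|)$ and $\eta=P_mb$. Fix $\zeta\in\Omega$ and freeze the roots at $\zeta$. Define
\[
F_k=\prod_{j\le k}(D-\lambda_j(\zeta))\prod_{j>k}(D-\mu_j)\,y,\qquad u_k=\prod_{j<k}(D-\lambda_j(\zeta))\prod_{j>k}(D-\mu_j)\,y .
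\]
All these factors have constant coefficients, so they commute. Therefore
\[
F_{k-1}=(D-\mu_k)u_k,\qquad F_k-F_{k-1}=(\mu_k-\lambda_k(\zeta))u_k .
\]
Since $1+|\lambda_j(\zeta)|\le(1+\frac1{4m})(1+|\mu_j|)$, we have $|\mu_k||u_k(\pm1)|\le2\eta$. Applying \eqref{one} to $u_k$ gives
\[
\|F_k-F_{k-1}\|_\Omega\le\frac1{4m}\big(\|F_{k-1}\|_\Omega+2\eta\big).
\]
By induction,
\[
\|F_m-F_0\|_\Omega\le(e^{1/4}-1)\big(\|F_0\|_\Omega+2\eta\big)\le\tfrac13\big(\|F_0\|_\Omega+2\eta\big).
\]
The differential equation says that $F_m(\zeta)=0$, so the right-hand side bounds $|F_0(\zeta)|$. But $F_0$ does not depend on $\zeta$. Taking the maximum over $\zeta$ yields $\|F_0\|_\Omega\le\eta$.

Finally, let $v_k=\prod_{j\le k}(D-\mu_j)\,y$, so that $v_0=y$ and $v_m=F_0$. With $\gamma=2+1/\sin\beta$, inequality \eqref{one} gives
\[
\frac{\|v_{k-1}\|_\Omega}{P_{k-1}}\le b+\gamma\,\frac{\|v_k\|_\Omega}{P_k},\qquad\text{while}\qquad\frac{\|v_m\|_\Omega}{P_m}\le b .
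\]
Thus $\|y\|_\Omega\le(1+\gamma+\dots+\gamma^m)b\le(1+\gamma)^mb$, and $1+\gamma\le4/\sin\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Take $Z$ from Lemma~\ref{l1}, and put
\[
\beta=\frac1{2R^2},\qquad h=\frac{\varrho}{640\Delta R^3}.
\]
Then $\sin\beta\ge1/(4R^2)$. The $R$ scalar equations have at most $R^2$ characteristic roots $\mu$ at $z_0$ in all. For each non-zero $\mu$, the inequality $|\Re(e^{i\theta}\mu)|\ge|\mu|\sin2\beta$ fails on a set of $\theta$ of measure $4\beta$ modulo $\pi$. As $4\beta R^2<\pi$, some $\theta$ satisfies all these inequalities.

Substitute $z=z_0+he^{i\theta}w$. This multiplies every characteristic root by $he^{i\theta}$. By \eqref{slow}, the relative variation of each root on $\Omega$ is at most $1/(16R^3)\le\sin\beta/(4R)$. Hence Lemma~\ref{l2} applies to every entry of every solution of \eqref{lax}.

Let $T$ be the matrix that carries the value of a solution of \eqref{sys} at $w=-1$ to its value at $w=1$. Take a singular value decomposition $Tv_j=\sigma_ju_j$, where $(u_j)$ and $(v_j)$ are orthonormal bases and $\sigma_j>0$. Let $Y$ be the fundamental matrix whose $j$th column $y_j$ equals $v_j$ at $w=-1$, and let $\eta_j$ be the $j$th row of $Y^{-1}$. Then $\Pi_j=y_j\eta_j$ solves \eqref{lax}, and
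\[
\Pi_j\big|_{w=-1}=v_jv_j^*,\qquad\Pi_j\big|_{w=1}=Tv_jv_j^*T^{-1}=u_ju_j^* .
\]
So $\Pi_j$ has norm $1$ at both points.

In the variable $w$, the coefficient matrix has norm at most $M/640$ for $|w|\le2$. By Gr\"onwall's inequality, $\|\Pi_j\|\le2$ in the discs of radius $1/(1+M)$ about $\pm1$. By Cauchy's inequality, the derivatives of $\Pi_j$ of order less than $R$ at $\pm1$ have norm at most $2(R(1+M))^{R-1}$. Lemma~\ref{l2}, applied to each entry, now gives
\begin{equation}\label{proj}
\|y_j\|\,\|\eta_j\|=\|\Pi_j\|\le B_0:=2r(16R^2)^R\big(R(1+M)\big)^{R-1}\qquad\text{on }\Omega .
\end{equation}
In particular, \eqref{proj} holds on the closed disc $\mathcal D$ with centre $z_0$ and radius $\varrho/(2560\,dr^{14})\le h\sin\beta$.

Multiply each $y_j$ by a constant so that $\|y_j(z_0)\|=1$. This does not change $\Pi_j$, and Gr\"onwall's inequality gives $|\log\|y_j\||\le M$ on $\mathcal D$. Let $Q_j$ be a holomorphic function in the interior of $\mathcal D$ whose real part solves the Dirichlet problem with boundary values $\log\|y_j\|$. Then $|\Re Q_j|\le M$.

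On the boundary circle, $\|e^{-Q_j}y_j\|=1$ and $\|e^{Q_j}\eta_j\|\le B_0$. By the maximum principle, $\|e^{-Q_j}y_j\|\le1$ and $\|e^{Q_j}\eta_j\|\le B_0$ throughout the disc. Set $Q=\diag(Q_j)$ and $G=r^{-1/2}Ye^{-Q}$. Then $Ge^Q$ is a fundamental matrix, $\|G\|\le1$, and
\[
\|G^{-1}\|\le rB_0\le2\big(16R^3(1+M)\big)^R\le\big(32r^6(1+M)\big)^{r^2}.
\]
This proves Theorem~\ref{t1}.\qed

\section{Error bounds}\label{s3}

Let $A$ and $M$ be as in Theorem~\ref{t2}, and write $B=(32r^6(1+M))^{r^2}$. A \emph{dyadic interval} is one obtained from $[0,1]$ by repeated bisection. Call such an interval $[x_0-\rho,x_0+\rho]$ \emph{regular} if, on the disc $|z-x_0|\le2\rho$, there is a fundamental matrix $Ge^Q$ with $G$ and $Q$ holomorphic, $Q$ diagonal, and
\[
\|G\|\le1,\qquad\|G^{-1}\|\le B,\qquad\|\Re Q\|\le M .
\]

\begin{lemma}\label{l3}
Only $\OO(d^2r^{22}\log M)$ dyadic intervals are not regular.
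\end{lemma}

\begin{proof}
If $\rho\le1/(4M)$, take $Q=0$ and let $G$ be the fundamental matrix with $G(x_0)=\frac12I$. Gr\"onwall's inequality shows that the interval is regular. This leaves $\OO(\log M)$ values of $\rho$.

Put $H=7680\,dr^{14}$. If $H\rho>1$, there are fewer than $H$ dyadic intervals of half-length $\rho$. If $H\rho\le1$, Theorem~\ref{t1} with $\varrho=H\rho$ shows that the interval is regular unless $x_0$ lies within $H\rho$ of $Z$. This happens for at most $4dr^8(H+1)$ intervals.
\end{proof}

To prove Theorem~\ref{t2}, start from $[0,1]$ and bisect every interval that is not regular. By Lemma~\ref{l3}, we end with $\OO(d^2r^{22}\log M)$ regular intervals. On one of them, let $G_n$ and $Q_n$ be the Taylor polynomials of degree $n$ at $x_0$. Cauchy's inequality, and its analogue for the real part, give
\[
\|G-G_n\|\le2^{-n},\qquad\|Q-Q_n\|\le2M\,2^{-n}
\]
on the interval. Take $n=\lceil\log_2(16MB/\varepsilon)\rceil$. Then $\|G_n^{-1}\|\le2B$ and $Ge^Q=(I+F)G_ne^{Q_n}$, where
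\[
\|F\|=\big\|(Ge^{Q-Q_n}-G_n)G_n^{-1}\big\|\le10MB\,2^{-n}\le\varepsilon .
\]
This proves Theorem~\ref{t2}.\qed

\section{Computation of the solutions}\label{s4}

The proof of Theorem~\ref{t1} uses the matrix $T$, which is what we want to compute. The algorithm therefore uses that theorem only as a guarantee that a certain search succeeds. It never has to find the set $Z$.

\subsection{Preliminaries}\label{s41}

We use three standard facts. Linear algebra over $\mathbb Q(i)$, including Gram--Schmidt orthogonalisation, takes polynomial time \cite{Schrijver}. So does the approximation of the zeros of a polynomial in one variable \cite{Pan}. So does the evaluation of the elementary functions in floating-point form \cite{BZ}.

Let a rational function over $\mathbb Q(i)$ have no poles on an interval with rational ends, and let $\ell$ be the length of these data. By the usual root separation bounds, the poles are at distance at least $2^{-\ell^{\OO(1)}}$ from the interval. We can therefore cut the interval into polynomially many pieces, each shorter than a quarter of its distance from the poles. The Taylor series on each piece converges geometrically. Thus the function can be approximated by piecewise polynomials, and integrated, to $p$ bits in time polynomial in $\ell+p$.

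Consequently it suffices to prove Theorem~\ref{t3} for polynomial $A$. The truncation error is absorbed in $E$, and the pieces are treated in turn. The working precision below does not depend on the initial vector, so it does not grow from piece to piece.

Let $A$ be a polynomial matrix, and let $S$ be $p$ plus the length of $A$. Choose an integer $M\ge2$ as in Theorem~\ref{t2}, with $\log M=S^{\OO(1)}$. We introduce an integer $n\ge S$, which serves both as a degree and as a precision. Call a quantity
\begin{itemize}
\item \emph{moderate} if it is bounded by $(2n)^{S^{\OO(1)}}$;
\item \emph{negligible} if it is bounded by $2^{-n}$ times a moderate quantity.
\end{itemize}
The numbers $M$, $B$ and $2^p$ are moderate, and so is the $S^{\OO(1)}$th power of a moderate quantity. Only finitely many estimates of this kind occur below. We may therefore take $n=S^c$, with a large absolute integer $c$, so that each negligible quantity is smaller than each reciprocal of a moderate quantity with which it is compared.

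\subsection{Finding an approximate solution of \eqref{lax}}

Given a dyadic interval, substitute $z=x_0+\rho\zeta$. We keep the letter $A$ for the new coefficient matrix, whose norm is at most $M$ for $|\zeta|\le1$. For a matrix polynomial $X$, let $|X|^2$ be the sum of the squared moduli of all its coefficients. On the space of matrix polynomials of degree at most $n$, which has dimension $N=r^2(n+1)$, consider the positive definite Hermitian form
\[
\mathcal H(X)=|X|^2+4^n\,|X'-AX+XA|^2 .
\]
Put $B_1=2r^2B(n+2+2M)$, a moderate number. By Gram--Schmidt orthogonalisation and scaling by powers of $2$, compute an $\mathcal H$-orthogonal basis $X_1,\dots,X_N$ with $B_1^2\le\mathcal H(X_i)<4B_1^2$. For $c\in\mathbb C^N$, let $\Phi(c)$ be the discriminant of the characteristic polynomial of $\sum c_iX_i(0)$. This is a homogeneous polynomial in $c$ of degree $k=r(r-1)$.

\begin{lemma}\label{l4}
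If the interval is regular, there is $c^*$ with all $|c_i^*|\le1$ and $|\Phi(c^*)|\ge1$.
\end{lemma}

\begin{proof}
The matrix $X_*=G\diag(1,\dots,r)G^{-1}$ solves \eqref{lax}, because $\diag(1,\dots,r)$ commutes with $e^Q$. Its norm is at most $rB$ for $|\zeta|\le2$. Let $X$ be its Taylor polynomial of degree $n$. On the unit circle,
\[
\|X_*-X\|\le rB\,2^{-n},\qquad\|X_*'-X'\|\le rB(n+2)2^{-n}.
\]
By Parseval's identity, $\mathcal H(X)\le B_1^2$. Hence $X=\sum c_i^*X_i$ with $|c_i^*|\le1$. The eigenvalues of $X(0)$ are $1,\dots,r$, so $|\Phi(c^*)|\ge1$.
\end{proof}

A \emph{trial} consists of two steps. First choose a uniformly random point $c$ of the cube $V=\{|\Re c_i|,|\Im c_i|\le1\}$, rounded to $n$ binary places. Then test exactly whether
\begin{equation}\label{test}
|\Phi(c)|\ge\tfrac12(128N)^{-k}.
\end{equation}
We use the inequality of Brudnyi and Ganzburg \cite{BG}: if $f$ is a real polynomial, $V$ is a convex body in $\mathbb R^l$ and $U\subset V$ has positive measure, then
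\[
\sup_V|f|\le\big(4l\operatorname{vol}V/\operatorname{vol}U\big)^{\deg f}\sup_U|f| .
\]
Apply it to $|\Phi|^2$, with $l=2N$. For a regular interval, Lemma~\ref{l4} shows that $|\Phi|\ge(128N)^{-k}$ on at least $\frac{15}{16}$ of $V$. Rounding changes $\Phi$ by a negligible amount. Thus a trial on a regular interval succeeds with probability at least $\frac{15}{16}$.

Starting from $[0,1]$, make $n$ trials on the current interval. Accept it if one of them succeeds, and otherwise bisect it and treat both halves. If no regular interval is rejected, Lemma~\ref{l3} bounds the number of intervals examined by some $L=S^{\OO(1)}$. If more than $L$ intervals are needed, start again. The probability of a restart is at most $16^{-n}L<\frac12$. Hence, in expected polynomial time, we obtain a partition of $[0,1]$ into at most $L$ accepted intervals.

For fixed $r\ge2$ the random choice can be avoided. By Lemma~\ref{l4}, some monomial of $\Phi$ has a coefficient of modulus at least $N^{-k}$. It involves at most $k$ variables; set the others equal to zero. By interpolation, $|\Phi(c)|\ge\gamma_rN^{-k}$ at some point whose remaining coordinates lie in $\{0,1/k,\dots,1\}$, where $\gamma_r$ is a positive rational number depending only on $r$. There are polynomially many points of this form. We try them all, using this threshold in \eqref{test}. For $r=1$ we have $\Phi=1$, and no search is needed.

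\subsection{Construction of a fundamental matrix}

Consider an accepted interval, regular or not, and let $X=\sum c_iX_i$ come from the successful trial. Since $\mathcal H(X)\le8NB_1^2$, the matrices $X$ and $X'$ are moderate on $[-1,1]$, and $X'-AX+XA$ is negligible there. The eigenvalues of $X(0)$ are moderate. By \eqref{test}, so are the reciprocals of their differences.

Compute numbers $\xi_1,\dots,\xi_r\in\mathbb Q(i)$ within $2^{-n}$ of these eigenvalues, and put
\[
P_j(\zeta)=\prod_{i\ne j}\frac{X(\zeta)-\xi_iI}{\xi_j-\xi_i}.
\]
On $[-1,1]$ the matrices $P_j$ and $P_j'$ are moderate. By Leibniz's rule,
\begin{equation}\label{almost}
P_j'-AP_j+P_jA\quad\text{is negligible.}
\end{equation}

For $1\le l\le r$, the derivative $(\tr X^l)'=l\tr\big(X^{l-1}(X'-AX+XA)\big)$ is negligible. By Newton's identities, the characteristic polynomial of $X(\zeta)$ varies by a negligible amount. By Rouch\'e's theorem, its zeros stay within a negligible distance of the $\xi_j$.

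Thus $X(\zeta)$ has simple eigenvalues, and its spectral projections $\Pi_j(\zeta)$ differ negligibly from $P_j(\zeta)$. We may write $\Pi_j=g_jh_j^*$, where $\|g_j\|=1$ and $h_i^*g_j=\delta_{ij}$. The norm $\|h_j\|$ is moderate and at least $1$.

Let $e_1,\dots,e_r$ be the coordinate vectors. For each $j$ and each $\zeta\in[-1,1]$, at least one of the real polynomials
\[
\phi_{jl}(\zeta)=\|P_j(\zeta)e_l\|^2-\frac1{2r},\qquad 1\le l\le r,
\]
is positive. Cut $[-1,1]$ at rational points, so that every zero in $[-1,1]$ of every non-zero $\phi_{jl}$ lies within $2^{-n}$ of a cut point. This gives polynomially many subintervals.

On each subinterval, and for each $j$, choose $l=l(j)$ with $\phi_{jl}>0$ at the midpoint. Every point of the subinterval is then within $2^{1-n}$ of a point where $\phi_{jl}\ge0$. Since $\phi_{jl}'$ is moderate, $\|P_je_l\|^2\ge1/(4r)$ on the whole subinterval. Define
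\[
\tilde g_j=P_je_{l(j)},\qquad\tilde G=(\tilde g_1,\dots,\tilde g_r),\qquad\tilde\lambda_j=\frac{\tilde g_j^*P_jAe_{l(j)}}{\|\tilde g_j\|^2}.
\]
For real $\zeta$, these are rational functions over $\mathbb Q(i)$, computable in polynomial time.

The matrix $\tilde G$ differs negligibly from the matrix with columns $(h_j^*e_{l(j)})g_j$. The inverse of the latter has the moderate rows $h_j^*/(h_j^*e_{l(j)})$. Hence $\tilde G^{-1}$ is moderate.

As $\Pi_j$ has rank one, $\Pi_jAe_{l(j)}$ is a moderate multiple of $\Pi_je_{l(j)}$. Since $\tilde\lambda_j\tilde g_j$ is the orthogonal projection of $P_jAe_{l(j)}$ onto $\tilde g_j$, the difference $P_jAe_{l(j)}-\tilde\lambda_j\tilde g_j$ is negligible. Together with \eqref{almost}, this shows that $\tilde g_j'-A\tilde g_j+\tilde\lambda_j\tilde g_j$ is negligible.

Let $[a,b]$ be the subinterval and put $\tilde Q(\zeta)=\diag\big(\int_a^\zeta\tilde\lambda_j\big)$. Then $\tilde Ge^{\tilde Q}$ is an exact fundamental matrix of $y'=(A+E_0)y$, where
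\[
E_0=(\tilde G'-A\tilde G+\tilde G\tilde Q')\tilde G^{-1}
\]
is negligible.

\subsection{Proof of Theorem \ref{t3}}

We pass through the subintervals from left to right. Given the current floating-point vector $y_a\ne0$, put
\[
\hat y(\zeta)=\tilde G(\zeta)e^{\tilde Q(\zeta)}\tilde G(a)^{-1}y_a .
\]
Compute $\tilde G(a)^{-1}y_a$ exactly. Compute $\tilde Q(b)$ within $2^{-n}$, as in Section~\ref{s41}. Form $e^{\tilde Q(b)}\tilde G(a)^{-1}y_a$ as a floating-point vector with negligible relative error. Multiply by $\tilde G(b)$ and round to $n$ significant bits.

Since $\tilde Q(b)$ is moderate, the exponents have polynomial length, and these operations take polynomial time. Since $\tilde G(b)$ and its inverse are moderate, the result is $y_b=(I+F)\hat y(b)$ for a negligible constant matrix $F$.

Let $\psi(\zeta)=(\zeta-a)/(b-a)$. The function $(I+\psi F)\hat y$ joins $y_a$ to $y_b$ and satisfies $y'=(A+E)y$, with
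\[
E=\big(\psi'F+\psi(FA-AF)+(I+\psi F)E_0\big)(I+\psi F)^{-1}.
\]
The integral of $\|E\|$ over $[a,b]$ is negligible, and it is unchanged on returning to the original variable. Summing over the polynomially many subintervals gives \eqref{back}.\qed

\section{The Hankel and Bessel functions}\label{s5}

In this section we prove Theorem~\ref{t4}. Let $\Lambda$ be the length of $(\nu,z)$. The words moderate and negligible have the meaning of Section~\ref{s41}, with $S=\Lambda+p$. For a solution $y$ of Bessel's equation, the sizes of $(y,y')$ and $(y,zy')$ differ by a moderate factor.

\subsection{Reductions}

The case $\nu=0$ follows from $\nu=1$, because $\mathcal C_0=\mathcal C_1'+\mathcal C_1/z$ and $\mathcal C_0'=-\mathcal C_1$. By \cite[\S10.27]{NIST}, the three functions in the theorem are explicit exponential multiples of $I_\nu(ze^{-\pi i/2})$ and $K_\nu(ze^{\mp\pi i/2})$.

We therefore rename the variable and work with the modified equation
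\begin{equation}\label{mod}
\frac{d^2y}{dx^2}=q\,y,\qquad q=\nu^2+z^2,\qquad z=e^x .
\end{equation}
We write $\|y\|$ for the norm of $(y,dy/dx)$, and put $K^{[m]}(z)=K_\nu(ze^{m\pi i})$. It is enough to compute $I_{\pm\nu}$ and $K^{[m]}$ for $|m|\le1$, at a given point $z_*$. By the symmetries $\nu\mapsto-\nu$ and complex conjugation, we may assume that $\alpha=\arg\nu\in[0,\frac\pi2]$.

Replacing $z$ by $ze^{j\pi i}$ permutes the $K^{[m]}$ and multiplies $I_{\pm\nu}$ by $e^{\pm j\pi i\nu}$. We may thus rotate $z_*$ through $j\pi$, with $j=\OO(\Lambda)$, if we allow $m=\OO(\Lambda)$. The Wronskians with respect to $x$ are \cite[\S\S10.28, 10.34]{NIST}
\begin{equation}\label{wr}
\begin{gathered}
\WW(K^{[m]},I_{\pm\nu})=e^{\mp m\pi i\nu},\qquad\WW(I_\nu,I_{-\nu})=-\frac2\pi\sin\pi\nu,\\
\WW(K^{[l]},K^{[m]})=-\pi i\,\frac{\sin((m-l)\pi\nu)}{\sin\pi\nu},
\end{gathered}
\end{equation}
with the limit taken for integer $\nu$. An integer multiple of $\nu$ is either an integer or at distance at least $2^{-\OO(\Lambda)}$ from the integers. Hence each quantity in \eqref{wr} is either recognised as zero or computed with negligible relative error, in polynomial time.

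\subsection{The paths of integration}

Using principal branches, define
\begin{align*}
\omega&=\nu(1+z^2/\nu^2)^{1/2},&\xi&=\omega+\nu\big(x-\log\nu-\log(1+\omega/\nu)\big)&&\text{for }|z|\le|\nu|,\\
\omega&=z(1+\nu^2/z^2)^{1/2},&\xi&=\omega-\nu\arcsinh(\nu/z)&&\text{for }|z|\ge|\nu|.
\end{align*}
In both cases $\omega^2=q$ and $d\xi=\omega\,dx$, and the square root has its argument in $[-\frac\pi4,\frac\pi4]$. The two definitions agree on the arc $z=|\nu|e^{i\varphi}$, $|\varphi-\alpha|\le\frac\pi2$. Our paths will meet the circle $|z|=|\nu|$ only on this arc.

The function $\Re\xi$ is non-decreasing along each of the following curves.
\begin{itemize}
\item[(a)] A spiral $x=x_1+te^{-i\alpha/2}$ in $|z|\le|\nu|$, with $t$ increasing. Here the argument of $d\xi/dt$ is within $\frac\pi4$ of $\frac\alpha2$.
\item[(b)] The arc $\frac\pi2\le\varphi\le\alpha+\frac\pi2$ of the circle, described clockwise. Here
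\[
\Re\,d\xi=-|\nu|\,(2\cos(\varphi-\alpha))^{1/2}\sin\tfrac12(\varphi+\alpha)\,d\varphi .
\]
\item[(c)] A horizontal line in $|z|\ge|\nu|$, described from left to right. Here $d\xi=(1+\nu^2/z^2)^{1/2}dz$.
\end{itemize}

A path of the \emph{first kind} comes from $0$ along a spiral (a) and reaches the circle with $|\varphi-\alpha|\le\frac\pi2$. If $\varphi>\frac\pi2$, it follows the arc (b) to $\varphi=\frac\pi2$. It then runs horizontally to $+\infty$.

A path of the \emph{second kind} comes horizontally from $-\infty$, with $\frac\pi2\le\arg z\le\pi$. It either is a full line with $\Im z\ge|\nu|$, or meets the circle on the arc (b), follows it to $\varphi=\frac\pi2$, and then runs horizontally to $+\infty$.

After a rotation through $\OO(\Lambda)$ multiples of $\pi$, the point $z_*$ lies on one of these paths. There are three cases.
\begin{itemize}
\item If $|z_*|\le|\nu|$, follow the spiral through $z_*$ to the circle and reduce $\varphi$ modulo $\pi$.
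\item If $|\Im z_*|\ge|\nu|$, rotate $z_*$ into the upper half-plane and use a full line.
\item Otherwise, rotate so that $|\arg z_*|<\frac\pi2$ and go left to the circle, meeting it with $|\varphi|<\frac\pi2$. If $\varphi\ge\alpha-\frac\pi2$, then $z_*$ lies on a path of the first kind. If not, $z_*e^{\pi i}$ lies on a path of the second kind.
\end{itemize}
These decisions need only be made to precision $2^{-n}$, since a negligible change in $x$ makes a negligible relative change in $(y,dy/dx)$.

\subsection{Proof of Theorem \ref{t4}}

Let $v=K_\nu$. Let $u=I_\nu$ for a path of the first kind, and $u=K^{[-1]}$ for one of the second kind. By \eqref{wr}, $|\WW(u,v)|$ is $1$ or $\pi$. Cut off the spiral at $|z|=\min(1,|\nu|,|z_*|)$, and the horizontal ends at $|\Re z|=(|\nu|+1)^2+|z_*|+n$.

At the inner end, $\xi=\nu+\nu(x-\log2\nu)+\OO(1)$. The power series of $I_\nu$ and Stirling's formula show that $\|e^{-\xi}I_\nu\|$ is moderate there. (In such expressions the factor $e^{\pm\xi}$ is a constant, the value at the point concerned.) They also give $(I_\nu,dI_\nu/dx)$ in polynomial time, with an error that is a negligible multiple of $|e^\xi|$.

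At a horizontal end, $\xi=z+\OO(1)$. Use Hankel's expansion of $K_\nu$ and $K_{\nu+1}$, whose argument is now in the right half-plane. Each of its first $n$ terms is at most half the preceding one. The remainder is at most a constant times the first omitted term \cite[\S10.40(iii)]{NIST}. So at the initial point of either kind of path, $\|e^{-\xi}u\|$ is moderate and $e^{-\xi}(u,du/dx)$ is known with negligible error. The same holds for $v$, with $e^\xi$ in place of $e^{-\xi}$, at the terminal point.

In the $x$-plane the path has length $\OO(\Lambda+\log n)$. Along it, $q$ is moderate, and $\Re q$ and $\Im q$ have $\OO(\Lambda)$ intervals of monotonicity. Since $\Re\xi$ is monotonic, Lemma~\ref{la2} bounds the transfer matrix between any two points $x_1$, $x_2$ of the path, in either direction, by a moderate multiple of $\exp|\Re\xi(x_2)-\Re\xi(x_1)|$.

Cut the path into polynomially many pieces, of length at most $1$ in $x$ on (a) and (b), and at most $|z|/4$ in $z$ on (c). In a linear parameter on each piece, the coefficient matrix of \eqref{mod} is holomorphic and moderate on a disc of twice the size. We replace it by a polynomial over $\mathbb Q(i)$, with negligible error.

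Now apply the deterministic algorithm of Theorem~\ref{t3}, with $r=2$ and precision $n$. Carry $u$ forwards and $v$ backwards to $z_*$. By Lemma~\ref{la1}, with the weights $|e^{\xi}|$ and $|e^{-\xi}|$, the quantities $\|e^{-\xi}u\|$ and $\|e^{\xi}v\|$ are moderate at $z_*$. Moreover, we obtain $u$ and $v$, and their derivatives, with errors that are negligible multiples of $|e^\xi|$ and $|e^{-\xi}|$ respectively.

Let $f$ be the required function, one of $I_{\pm\nu}$ and $K^{[m]}$. Then
\[
f=au+bv,\qquad a=\frac{\WW(f,v)}{\WW(u,v)},\qquad b=\frac{\WW(u,f)}{\WW(u,v)}.
\]
By \eqref{wr}, we know $a$ and $b$ with negligible relative error. Also $|a|\le\|f\|\|v\|$ and $|b|\le\|f\|\|u\|$ at $z_*$. Hence $|ae^\xi|$ and $|be^{-\xi}|$ are moderate multiples of $\|f\|$. The error in $(f,df/dx)$ is therefore a negligible multiple of $\|f\|$, and Theorem~\ref{t4} follows.\qed

\section{Discussion}\label{s6}

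We have shown that a linear system with rational coefficients needs only logarithmically many Liouville--Green approximations on an interval, however its turning points are placed. We have also shown that such approximations can be found in polynomial time. For the Hankel and Bessel functions this gives guaranteed values at all orders and arguments, including the range of \eqref{nich} with arbitrary $\kappa$.

The results have definite limits. Theorem~\ref{t1} does not give $G$ and $Q$ in closed form, so it does not replace expansions such as \eqref{nich} as a source of explicit information. The powers of $r$ and $d$ are crude, and we make no claim that the algorithm, as written, is competitive in practice.

Some power of $M$ in \eqref{main} is unavoidable. For $A=\left(\begin{smallmatrix}0&M\\0&0\end{smallmatrix}\right)$, every solution of \eqref{lax} that is a projection of rank one has an upper right entry whose supremum on the unit disc is at least $M/3$. We do not know the best exponent.

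Three questions remain open. The first is whether random bits are needed when the dimension is part of the input. The second is whether Theorem~\ref{t4} extends to the hypergeometric functions with arbitrary complex parameters. Theorem~\ref{t3} applies to their differential equations, but a relative error bound also requires a choice of paths, as in Section~\ref{s5}. The third is whether Theorems~\ref{t1} and~\ref{t3} have analogues for linear difference equations.

\appendix

\section{Auxiliary estimates}\label{app}

The first lemma converts a backward error into an ordinary one. Let $T(t,s)$ be the transfer matrix of $y'=Ay$ from $s$ to $t$.

\begin{lemma}\label{la1}
Suppose that $\|T(t,s)\|\le Kw(t)/w(s)$ for $0\le s\le t\le1$, where $w$ is a positive function. If $y'=Ay$, $\tilde y'=(A+E)\tilde y$ and $y(0)=\tilde y(0)=y_0$, then
\[
\|\tilde y(1)-y(1)\|\le K\,\frac{w(1)}{w(0)}\Big(\exp\Big(K\int_0^1\|E\|\,dx\Big)-1\Big)\|y_0\| .
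\]
\end{lemma}

\begin{proof}
Iterate the identity $\tilde y(t)=T(t,0)y_0+\int_0^tT(t,s)E(s)\tilde y(s)\,ds$. In the term of order $k$ the weights telescope, so that term is at most $K^{k+1}\|y_0\|(\int\|E\|)^kw(1)/(k!\,w(0))$.
\end{proof}

The second lemma bounds the growth of solutions along a path that may pass through turning points.

\begin{lemma}\label{la2}
Let $q$ be holomorphic near a piecewise smooth path, and let $T$ be the transfer matrix for $(y,y')$ of $y''=qy$ along the path. With an absolute constant $C$,
\[
\|T\|\le C(1+\max|q|)^{1/2}\exp\Big(\int|\Re(\sqrt q\,dx)|+C\int|dx|+C\int\frac{|dq|}{1+|q|}\Big).
\]
If $\Re q$ and $\Im q$ each have at most $k$ intervals of monotonicity, the last integral is at most $4k\log(1+\max|q|)$.
\end{lemma}

\begin{proof}
Let $c$ be uniformly distributed in the unit disc. The mean of $|q+c|^{-1}$ is $\OO(1/(1+|q|))$, and that of $|q+c|^{-1/2}$ is $\OO(1)$. By Markov's inequality we can fix $c$ so that $\omega=(q+c)^{1/2}$ has no zero on the path, $1/\omega=\OO(1)$ at the terminal point, and
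\[
\int\frac{|d\omega|}{|\omega|}=\OO\Big(\int\frac{|dq|}{1+|q|}\Big),\qquad\int\frac{|dx|}{|\omega|}=\OO\Big(\int|dx|\Big).
\]
The functions $u_\pm=y'\pm\omega y$ satisfy
\[
u_\pm'=\pm\omega u_\pm+(\pm\omega'-c)\,\frac{u_+-u_-}{2\omega}.
\]
Hence the increase of $\log\max|u_\pm|$ is at most $\int|\Re(\omega\,dx)|+\int(|d\omega|+|dx|)/|\omega|$. Since $\omega$ is within $1$ of one of the values $\pm\sqrt q$, we have $|\Re(\omega\,dx)|\le|\Re(\sqrt q\,dx)|+|dx|$. Converting between $(y,y')$ and $u_\pm$ at the two ends gives the first assertion. For the second, bound the integrand by $|d\Re q|/(1+|\Re q|)+|d\Im q|/(1+|\Im q|)$.
\end{proof}

We can now prove Corollary~\ref{c1}. In case (i), Lemma~\ref{la1} applies with $K=w=1$. In case (ii), take $w(t)=\exp\int_0^t|\Re\sqrt q|\,dx$. Both $\log(1+\max|q|)$ and the number of intervals of monotonicity of $\Re q$ and $\Im q$ are polynomial in the length of $q$. By Lemma~\ref{la2}, we may choose $K$ with $\log K$ polynomial in this length. In either case it suffices to run the algorithm with $p+2\lceil\log_2K\rceil+1$ in place of $p$.\qed

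\end{document}
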